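# The coset construction of principal W-algebras at every level, and its unitary converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** For simply-laced $\mathfrak g$ we prove that the diagonal coset of $V^k(\mathfrak g)\otimes L_1(\mathfrak g)$ is a universal principal W-algebra for every $k\in\mathbb C$. It forms a dual pair with $V^{k+1}(\mathfrak g)$ exactly when $k$ is non-critical. Conversely, every unitary simple principal W-algebra of central charge less than the rank is a coset at a non-negative integer level. This completes the classification of unitary principal W-algebras of type ADE. In type A we also give a closed formula for generators of the coset in all weights.

## 1. Introduction

Let $\mathfrak g$ be a simply-laced simple Lie algebra of rank $r$ and Coxeter number $h$. Write $V^k$ and $\mathcal W^\ell$ for the universal affine vertex algebra and the universal principal W-algebra, and $L_k$ and $\mathcal W_\ell$ for their simple graded quotients. Then $L_1$ is the lattice vertex algebra $V_Q$ of the root lattice. Put
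$$A_k=V^k\otimes V_Q,\qquad C_k=A_k^{\mathfrak g[t]},\qquad \bar C_k=(L_k\otimes V_Q)^{\mathfrak g[t]},\qquad \kappa=k+h .$$
To $k$ we attach the level $\ell$ defined by
$$\ell+h=\frac{\kappa}{\kappa+1}\quad(\kappa\ne-1),\qquad\qquad \ell=-h\quad(\kappa=-1).\tag{1}$$
The second clause is the value suggested by Feigin–Frenkel duality.

### Previously known results

**The coset theorem.** The case $\mathfrak{sl}_2$ goes back to Goddard, Kent and Olive [GKO]. Arakawa and Jiang [AJ] proved $\bar C_k\cong\mathcal W_\ell$ for $\mathfrak{sl}_3$ and positive integers $k$. The best general result is due to Arakawa, Creutzig and Linshaw [ACL]. They proved $C_k\cong\mathcal W^\ell$ for $\kappa\notin\mathbb Q_{\le0}$, and that $C_k$ and $V^{k+1}$ form a dual pair in $A_k$ for generic $k$. They also proved $\bar C_k\cong\mathcal W_\ell$ for admissible $k$, which Arakawa, Creutzig and Kawasetsu [ACK] extended to $\kappa\notin\mathbb Q_{\le0}$. Another proof at generic level is in [CN].

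**Unitarity.** The algebra $\mathcal W_\ell$ is unitary if $k\in\mathbb Z_{\ge0}$ [ACL]. Kac, Möseneder Frajria and Papi [KMP, Theorem 1.2] proved that it is unitary if its central charge satisfies $c\ge r$, extending [CTW]. They state the expectation that there are no other unitary cases [KMP, §4]. For $\mathfrak{sl}_2$ this is the theorem of Friedan, Qiu and Shenker [FQS]; for $\mathfrak{sl}_3$ see [Mi].

**Generators.** For $\mathfrak{sl}_N$, explicit coset fields were known in weight 3 [BBSS, AJ] and in weights 4 and 5 [Ah, AK].

### New results

**Theorem A.** *Let $k\in\mathbb C$ be arbitrary, and define $\ell$ by (1).*

1. *$C_k\cong\mathcal W^\ell$.*
2. *If $\kappa\ne0$, the commutant of $C_k$ in $A_k$ is the diagonal $V^{k+1}$. If $\kappa=0$, it is all of $A_k$.*
3. *$\bar C_k\cong\mathcal W^\ell$ if $\kappa\in\mathbb Q_{<0}$, and $\bar C_k\cong\mathcal W_\ell$ otherwise.*

Parts 1 and 3 are new for $\kappa\in\mathbb Q_{\le0}$, and part 2 removes the genericity hypothesis. The two cases in part 3 really differ. For $\mathfrak{sl}_2$ and $k=-6$, the coset $\bar C_k$ is the non-simple universal Virasoro algebra with $c=1/2$.

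**Theorem B.** *Let $\ell\ne-h$, and let $c$ be the central charge of $\mathcal W_\ell$. Then $\mathcal W_\ell$ is unitary, for some antilinear involution, if and only if $c\in[r,\infty)$ or*
$$c=r\Big(1-\frac{h(h+1)}{(k+h)(k+h+1)}\Big)\quad\text{for some }k\in\mathbb Z_{\ge0}.$$
*Thus the unitary $\mathcal W_\ell$ with $c<r$ are exactly the cosets $\bar C_k$ with $k\in\mathbb Z_{\ge0}$.*

The new part is "only if". It confirms the expectation of [KMP] in all simply-laced types.

**Theorem C.** *For $\mathfrak g=\mathfrak{sl}_N$ and every $k$, formula (7) below gives free generators $w_2,\dots,w_N$ of $C_k$ that are polynomial in $k$. Their images strongly generate $\bar C_k$.*

The main tool is a filtration whose associated graded object does not depend on the level. It controls $C_k$ at the levels where the projectivity used in [ACL] is unavailable.

## 2. Conventions and quoted results

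Fix $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ and identify $\mathfrak h=\mathfrak h^*$ so that roots have $(\alpha|\alpha)=2$. The symbols $\alpha_i,\rho,\theta,W,e_\alpha,f_\alpha$ have their usual meanings, and $G$ is the simply connected group. Let $P_1,\dots,P_r$ be homogeneous generators of $\mathbb C[\mathfrak g]^G$, of degrees $d_i\le h$. Put
$$\chi(q)=\prod_{i=1}^r\prod_{n\ge d_i}(1-q^n)^{-1}.$$

"Weight" means conformal weight, and $T$ is the translation operator. For $x\in\mathfrak g$, let $x'(n)$ and $x''(n)$ act on the two factors of $A_k$, and put $x(n)=x'(n)+x''(n)$. Let $\mathfrak g_{<0}=t^{-1}\mathfrak g[t^{-1}]$. We identify $V^k$ with the fixed vector space $U(\mathfrak g_{<0})$, so that all operators are polynomial in $k$.

Let $\pi^\nu$ be the Heisenberg vertex algebra of $\mathfrak h$ with form $\nu(\cdot|\cdot)$. For a Heisenberg current $a$ put
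$$\mathcal E_a(z)=\exp\Big(\sum_{n>0}\frac{a(-n)}nz^n\Big)\exp\Big(-\sum_{n>0}\frac{a(n)}nz^{-n}\Big).$$

We use the following standard results.

**(F1)** [Fr] The algebra $I=\operatorname{Sym}(\mathfrak g_{<0})^{\mathfrak g[t]}$ is the polynomial algebra on the elements $T^nP_i$, $n\ge0$, where $P_i\in\operatorname{Sym}(\mathfrak gt^{-1})$. Its character is $\chi$.

**(F2)** [FF, Fr] The centre $\mathfrak z=(V^{-h})^{\mathfrak g[t]}$ is isomorphic to $\mathcal W^{-h}$. It is freely generated by vectors $z_i$ of weight $d_i$ with PBW symbols $P_i$.

**(F3)** [FBZ, Ch. 15], [Ar], [ACL] Let $\nu=\ell+h$. For every $\ell$, the algebra $\mathcal W^\ell$ has character $\chi$ and the Miura homomorphism $\Upsilon:\mathcal W^\ell\to\pi^\nu$ is injective. These constructions are defined over $\mathbb C[\nu]$, so in each weight the image varies continuously with $\nu$. For generic $\nu$,
$$\Upsilon(\mathcal W^\ell)=\bigcap_i\ker\operatorname{Res}_z\mathcal E_{-\alpha_i/\nu}(z).$$

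**(F4)** [FF], [KMP, §4] For every $\nu\neq0$ one has $\mathcal W^{\nu-h}\cong\mathcal W^{1/\nu-h}$. The central charge is $c=r\big(1-h(h+1)(\nu-1)^2/\nu\big)$.

**(F5)** [KK] At a non-critical level, suppose that $L(\Lambda')$ is a composition factor of the Verma module $M(\Lambda)$. Then $\Lambda'$ is obtained from $\Lambda$ by a sequence of steps $\Xi\mapsto\Xi-n\beta$, where $\beta$ is a positive real root and $n=(\Xi+\hat\rho|\beta)\in\mathbb Z_{>0}$.

## 3. The associated graded of the coset

Let $M$ be a $\mathbb Z_{\ge0}$-graded $\hat{\mathfrak g}$-module of level $k$ with finite-dimensional graded pieces. Put $C(M)=(M\otimes V_Q)^{\mathfrak g[t]}$. The first lemma is essentially [ACL, Lemma 2.1] together with the argument of [ACK, Theorem 4.1].

**Lemma 1.** *Suppose $\kappa+1\notin\mathbb Q_{\le0}$.*

(a) *The functor $C$ is exact.*

(b) *A nondegenerate contravariant form on $M$ induces a nondegenerate form on $C(M)$.*

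(c) *Let $M$ be the Weyl module whose top is the irreducible $\mathfrak g$-module $E_\lambda$, placed in degree $n$. Then $\operatorname{ch}C(M)=q^n\operatorname{ch}(E_\lambda\otimes V_Q)^{\mathfrak g}$.*

*Proof.* Let $S$ be the zero mode of the diagonal Sugawara field. By induction on the degree, its eigenvalues on $M\otimes V_Q$ have the form
$$\frac{(\lambda'|\lambda'+2\rho)}{2(\kappa+1)}+j,$$
with $\lambda'$ dominant integral and $j\in\mathbb Z_{\ge0}$. Such a number is never a negative integer, and it is zero only when $\lambda'=0$ and $j=0$.

Hence $t\mathfrak g[t]$ kills the generalized kernel of $S$. On that space $S$ is a nonzero multiple of the Casimir operator, so $\mathfrak g$ kills it too. Thus $C(M)$ is the generalized kernel of $S$. This gives (a), and it gives (b) because $S$ is self-adjoint.

In (c), $M\otimes V_Q$ is induced from the $\mathfrak g[t]$-module $E_\lambda\otimes V_Q$. It is therefore filtered by the Weyl modules with tops $E_\lambda\otimes(V_Q)_j$. Each of them contributes the $\mathfrak g$-invariants of its top. ∎

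The subspace of $V_Q$ of $\mathfrak h$-weight $\beta\in Q$ has character $q^{|\beta|^2/2}\prod_n(1-q^n)^{-r}$. By the Weyl character and denominator formulas, for $\kappa+1\notin\mathbb Q_{\le0}$ we get
$$\operatorname{ch}C_k=\frac{\sum_{w\in W}\operatorname{sgn}(w)q^{|\rho-w\rho|^2/2}}{\prod_n(1-q^n)^r}=\frac{\prod_{\alpha>0}(1-q^{(\rho|\alpha)})}{\prod_n(1-q^n)^r}=\chi(q).\tag{2}$$
The last equality holds because the number of positive roots of height $j$ is $\#\{i:d_i>j\}$.

Now let $k$ be arbitrary. Filter $A_k$ by $F_pA_k=F_pV^k\otimes V_Q$, using the PBW filtration on the first factor only. Then $\operatorname{gr}A_k=\operatorname{Sym}(\mathfrak g_{<0})\otimes V_Q$. We regard this as the space of polynomial maps
$$f:\mathfrak g[[t]]\to V_Q,$$
where $x(-n-1)$ is the function $X=\sum X_jt^j\mapsto(x|X_n)$. The central term lowers the filtration. So $Y\in\mathfrak g[t]$ acts on $\operatorname{gr}A_k$, independently of $k$, by
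$$(Y\cdot f)(X)=Yf(X)-df_X([Y,X]).\tag{3}$$

Call $X$ *regular* if $X_0$ is regular semisimple. Such an $X$ is $G[[t]]$-conjugate to an element of $\mathfrak h[[t]]$. Its centralizer $\mathfrak c(X)\subset\mathfrak g[[t]]$ is therefore conjugate to $\mathfrak h[[t]]$. The gradients $\nabla P_i(X)$ form a $\mathbb C[[t]]$-basis of $\mathfrak c(X)$, since the Jacobian of the $P_i|_{\mathfrak h}$ is nonzero at regular points.

**Lemma 2.** *If $\mathfrak c(X)f(X)=0$ for all regular $X$, then $f\in\operatorname{Sym}(\mathfrak g_{<0})\otimes\mathbf 1$.*

*Proof.* We have $V_Q^{\mathfrak h[t]}=\mathbb C\mathbf 1$, and $G[[t]]$ acts on $V_Q$ fixing $\mathbf 1$. Hence $f(X)\in\mathbb C\mathbf 1$ for regular $X$. By density this holds for all $X$. ∎

**Proposition 3.** *For every $k$ we have $\operatorname{gr}C_k=I\otimes\mathbf 1$. In each weight, the spaces $C_k$ form an algebraic vector bundle over the $k$-line. Any vectors $w_i\in C_k$ of weights $d_i$ with symbols $P_i$ freely generate $C_k$.*

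*Proof.* The symbol $f$ of a vector of $C_k$ is invariant under (3). Taking $Y\in\mathfrak c(X)$ and applying Lemma 2 gives $\operatorname{gr}C_k\subset I\otimes\mathbf 1$.

In each weight, $C_k$ is the kernel of a matrix polynomial in $k$. Its dimension is therefore at least the generic dimension, which is given by (2). By (F1) the inclusion is an equality, and the matrix has constant rank.

Finally, $(w_i)_{(-n-1)}$ multiplies symbols by $T^nP_i/n!$. So the ordered monomials in these modes, applied to $\mathbf 1$, form a basis of $C_k$. ∎

## 4. Proof of Theorem A, parts 1 and 3

The diagonal map $V^{k+1}\to A_k$ is injective, since on symbols it is $f\mapsto f\otimes\mathbf 1$.

If $\kappa=0$, then $C_k$ contains $\mathfrak z\otimes\mathbf 1$. If $\kappa=-1$, it contains the centre of the diagonal $V^{-h}$. In both cases (F2) and Proposition 3 show that the inclusion is an equality, which proves part 1 for these levels.

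Now assume $\kappa\ne0,-1$ and put $\nu=\kappa/(\kappa+1)$. As in [ACL], we compare the coset with $\mathcal W^\ell$ through screening operators. The new point is that our comparison map is injective at every level.

### Step 1. A Miura map for the coset

Let $\Lambda$ be the ghost system with generators $\psi_\alpha,\psi^*_\alpha$ for $\alpha>0$, of weights $1,0$ and cohomological degrees $-1,1$. Let $K=A_k\otimes\Lambda$ be the semi-infinite complex of the diagonal $\mathfrak n_+((t))$, with no character twist. Its differential is
$$\mathsf d=\mathsf d'+\sum_{\alpha>0}(e''_\alpha\psi_\alpha^*)_{(0)},$$
where $\mathsf d'$ is the standard differential of $V^k\otimes\Lambda$.

Let $\hat x\in V^k\otimes\Lambda$ be the usual ghost-corrected currents. We recall the following facts from [FBZ, §15.2].

- The subalgebra $B$ generated by the $\psi_\alpha^*$ and the $\hat x$, for $x\in\mathfrak b_-=\mathfrak h\oplus\mathfrak n_-$, is freely generated by them. It is stable under $\mathsf d'$ and lives in degrees $\ge0$.
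- $B^0$ is the affine vertex algebra of $\mathfrak b_-$ with form $\kappa(\cdot|\cdot)$.
- For $a\in\mathfrak h$,
$$\mathsf d'\psi_\alpha=\hat e_\alpha,\qquad \mathsf d'\hat a=0,\qquad \mathsf d'\hat f_{\alpha_i}=\hat\alpha_i(-1)\psi^*_{\alpha_i}+\kappa T\psi^*_{\alpha_i}.\tag{4}$$

Thus $B\otimes V_Q$ is a $\mathsf d$-stable vertex subalgebra of $K$.

Put $\tilde e_\alpha=\mathsf d\psi_\alpha=\hat e_\alpha+e''_\alpha$. The modes $\psi_\alpha(-n)$ and $\tilde e_\alpha(-n)$, for $n\ge1$, span an acyclic differential graded Lie superalgebra $\mathfrak a$. By PBW, $U(\mathfrak a)$ has cohomology $\mathbb C$. The action map
$$U(\mathfrak a)\otimes(B\otimes V_Q)\longrightarrow K\tag{5}$$
is an isomorphism of complexes. To see this, filter $K$ by $F_pA_k\otimes\Lambda$, and filter the left side by the number of factors $\tilde e$ and $\hat x$. On symbols, $\tilde e_\alpha(-n)$ and $\hat x(-n)$ act as multiplication by $e_\alpha(-n)$ and $x(-n)$. So the associated graded of (5) takes a PBW basis to a basis.

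It follows that the inclusion $B\otimes V_Q\to K$ is a quasi-isomorphism. Its inverse on cohomology is induced by the projection $p$ along $\mathfrak aK$. The vectors of $C_k$ are cocycles in $K$, so $p$ gives a homomorphism of vertex algebras
$$C_k\to H^0(K)\cong H^0(B\otimes V_Q)\subset B^0\otimes V_Q.$$
Composing with the quotient $B^0\to\pi^\kappa$ induced by $\mathfrak b_-\to\mathfrak h$, we obtain a graded homomorphism
$$\mu:C_k\to\pi^\kappa\otimes V_Q.$$

The map (5) involves only negative modes of the currents $x'$. Hence $\mu$ is the restriction of a linear map $U(\mathfrak g_{<0})\otimes V_Q\to\operatorname{Sym}(\mathfrak h_{<0})\otimes V_Q$ that does not depend on $k$. This linear map is filtered, and its associated graded is restriction of polynomial maps from $\mathfrak g[[t]]$ to $\mathfrak h[[t]]$.

Restriction is injective on $I$, because regular elements are dense and conjugate into $\mathfrak h[[t]]$. By Proposition 3, **$\mu$ is injective for every $k$**. Consequently $\mu(C_k)$ varies continuously with $k$ in each weight.

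### Step 2. The image lies in $\pi^\nu$

For $a\in\mathfrak h$, the vector $\hat a+a''\in B^0\otimes V_Q$ is a cocycle, and it commutes with $C_k$ in $K$. Write $a'$ also for the current of $\pi^\kappa$. Then $\mu(C_k)$ commutes with all $a'+a''$.

The commutant of these currents in $\pi^\kappa\otimes V_Q$ has $\mathfrak h$-weight zero, so it lies in $\pi^\kappa\otimes\pi^1$. Since $\kappa\ne-1$, it is generated by the orthogonal currents
$$\bar a=\frac{a'-\kappa a''}{\kappa+1}.$$
These have level $\nu$. Thus $\mu(C_k)\subset\pi^\nu$.

### Step 3. The screening equations

The algebra $B$ is graded by $\mathfrak h$-weights $-\beta$, where $\beta$ is a sum of positive roots, and $B_0=\pi^\kappa$. For $v\in C_k$ write $p(v)=\sum_\beta v_\beta$ with $v_\beta\in B^0_{-\beta}\otimes V_Q$. Then $v_0=\mu(v)$. The component of $\mathsf dp(v)=0$ in $B_{-\alpha_i}\otimes V_Q$ is
$$\mathsf d'v_{\alpha_i}+(e''_{\alpha_i}\psi^*_{\alpha_i})_{(0)}\,\mu(v)=0.$$

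We read this equation in $M_i\otimes V_Q$, where $M_i=B^1_{-\alpha_i}/\mathsf d'B^0_{-\alpha_i}$. The spaces $B^1_{-\alpha_i}$ and $B^0_{-\alpha_i}$ are free over $\operatorname{Sym}(\mathfrak h_{<0})$ on the vectors $T^n\psi^*_{\alpha_i}$ and $T^n\hat f_{\alpha_i}$ respectively. By (4) and $\kappa\neq0$, the quotient $M_i$ is the Fock module of highest weight $-\alpha_i$ generated by $\psi^*_{\alpha_i}$. Moreover $T$ acts on it in the standard way:
$$T\psi^*_{\alpha_i}=-\kappa^{-1}\alpha_i'(-1)\psi^*_{\alpha_i}.$$

Skew-symmetry gives $Y(\psi^*_{\alpha_i},z)b=e^{zT}Y(b,-z)\psi^*_{\alpha_i}$ for $b\in\pi^\kappa$. So the field $\psi^*_{\alpha_i}(z):\pi^\kappa\to M_i((z))$ is the standard vertex operator $\mathcal E_{-\alpha_i'/\kappa}(z)$. On $\pi^1$, the field $e''_{\alpha_i}(z)$ is $\mathcal E_{\alpha_i''}(z)$ followed by a lattice shift. Since $\alpha_i''-\alpha_i'/\kappa=-\bar\alpha_i/\nu$, we obtain
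$$\operatorname{Res}_z\mathcal E_{-\bar\alpha_i/\nu}(z)\,\mu(v)=0\qquad(1\le i\le r).$$

### Step 4. Conclusion

By (F3), $\mu(C_k)\subset\Upsilon(\mathcal W^\ell)$ for generic $k$. Equality holds because both spaces have character $\chi$.

In each weight, both sides are continuous maps from $\{\kappa\ne0,-1\}$ to a Grassmannian. They agree on a dense set, hence everywhere. (Such continuity arguments are familiar from dualities of W-algebras; see [CGN].) Since $\mu$ and $\Upsilon$ are injective, part 1 follows.

For part 3 there are three cases.

- If $\kappa\in\mathbb Q_{<0}$, then $V^k$ is simple. Indeed, the lowest degree of a nonzero proper submodule would be a positive integer of the form $(\lambda|\lambda+2\rho)/2\kappa$ with $\lambda$ dominant. So $\bar C_k=C_k\cong\mathcal W^\ell$.
- If $\kappa=0$, Lemma 1 shows that $\bar C_k$ is the image of $\mathfrak z\otimes\mathbf 1$. This image is $\mathbb C=\mathcal W_{-h}$.
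- The case $\kappa\notin\mathbb Q_{\le0}$ is [ACK, Theorem 4.3]. ∎

By Lemma 1 and the first case, $C_k\to\bar C_k$ is surjective for every $k$.

## 5. Proof of Theorem A, part 2

For $\kappa=0$, the algebra $C_k=\mathfrak z\otimes\mathbf 1$ is central in $A_k$. Assume $\kappa\ne0$.

Fix $i$ and put $d=d_i$. We first compute the subleading term of the generator $w_i$. Regard the vector $z_i$ of (F2) as an element of $U(\mathfrak g_{<0})=V^k$. Then $w_i-z_i\otimes\mathbf 1$ is $\mathfrak g$-invariant, has weight $d$, and lies in $F_{d-1}A_k$. For weight reasons, its class in $\operatorname{gr}_{d-1}$ has the form
$$X\mapsto (X_1|R_1(X_0))\,\mathbf 1+R_2(X_0)(-1)\mathbf 1,$$
with equivariant polynomial maps $R_1,R_2:\mathfrak g\to\mathfrak g$.

Apply $y(1)$ for $y\in\mathfrak g$. Equivariance gives $[X_0,R_1(X_0)]=0$, so by (3) the first term contributes zero. The second term contributes $(y|R_2(X_0))\mathbf 1$.

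The vector $y'(1)z_i$ is affine-linear in $k$ and vanishes at $k=-h$. Its coefficient of $k$ has class $(y|\nabla P_i(X_0))$ in $\operatorname{gr}_{d-1}$. Hence $y(1)w_i=0$ gives
$$R_2=-\kappa\nabla P_i .$$

Now let $v\in F_pA_k$ commute with $C_k$, and let $f\in\operatorname{gr}_p$ be its symbol. For $n\ge0$ we compute the class of $(w_i)_{(n)}v=0$ in $\operatorname{gr}_{p+d-1}$.

For $a\in F_sV^k$ and $n\geq 0$, the mode $a_{(n)}$ raises the filtration by at most $s-1$. The induced operation on symbols is independent of $k$. For $a=z_i$ this operation vanishes, because $z_i$ is central at the critical level. So $z_i\otimes\mathbf 1$ does not contribute. Neither do the terms of $w_i$ in $F_{d-1}V^k\otimes\mathbf 1$ or in $F_{d-2}A_k$.

Only the $R_2$ term remains, and in it only the negative modes of the first tensor factor contribute. We obtain
$$-\kappa\,\big(t^n\nabla P_i(X)\big)f(X)=0\qquad(n\ge0,\ 1\le i\le r).$$
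Thus $\mathfrak c(X)f(X)=0$ for regular $X$. By Lemma 2, $f$ is the symbol of a vector of the diagonal $V^{k+1}$. Subtract this vector from $v$ and induct on $p$. ∎

## 6. Proof of Theorem B

The algebra $\mathcal W_\ell$ has a unique invariant bilinear form with $(\mathbf 1,\mathbf 1)=1$. It is *unitary* if $(\Theta'a,b)$ is a positive definite Hermitian form for some antilinear involutive automorphism $\Theta'$ fixing the conformal vector. All automorphisms below preserve the grading.

Sufficiency is [KMP, Theorem 1.2] together with [ACL].

For necessity, suppose that $\mathcal W_\ell$ is unitary. Then $c$ is real and $c\geq 0$. Suppose $c<r$. By (F4), $\nu+\nu^{-1}>2$, so $\nu$ is positive and different from $1$. By duality we may assume $\nu<1$. Then $\nu=\kappa/(\kappa+1)$ with $\kappa>0$, and
$$c=r\Big(1-\frac{h(h+1)}{\kappa(\kappa+1)}\Big).$$
The inequality $c\ge0$ means $k\ge0$. It remains to show that **$\bar C_k$ is not unitary when $k>0$ is not an integer**. (The conformal vectors of $\bar C_k$ and $\mathcal W_\ell$ agree, since the weight 2 space is a line.)

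For real $k>0$, let $\Theta$ be the antilinear involution of $A_k$ induced by the compact real form of $\mathfrak g$. Then $H_k(a,b)=(\Theta a,b)$ is the product of the contravariant Hermitian forms of the two factors. Let $N_k$ be the maximal proper submodule of $V^k$. By Lemma 1, the radical of $H_k$ on $C_k$ is $C(N_k)$, and the quotient by it is $\bar C_k$.

Let $\Gamma$ be the group of diagram automorphisms of $\mathfrak g$. It acts on $C_k$ and preserves $H_k$. We will find a $\Gamma$-fixed vector of negative norm, and then show that no other involution can change its sign.

### 6.1. Where the radical begins

For $\Lambda=k\Lambda_0+\lambda-n\delta$ with $\lambda\in Q$, put $\varepsilon(\Lambda)=n+|\lambda|^2/2$. Modules of highest weight $\Lambda$ are graded with their top in degree $n$.

**Lemma 4.** *Let $k>0$.*

(a) *Let $\lambda\in Q$ be dominant, and let $M$ be a nonzero quotient of the Weyl module of highest weight $\Lambda$. Then $C(M)$ vanishes in weights below $\varepsilon(\Lambda)$. In weight $\varepsilon(\Lambda)$, the map $C(M)\to C(L(\Lambda))$ is an isomorphism of lines.*

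(b) *If $k$ is irrational, then $C(N_k)=0$. If $k$ has denominator $b$, then $C(N_k)$ vanishes in weights below $n_k(n_k+b)$, where $n_k=bk+(b-1)h+1$.*

*Proof.* Consider a step in (F5) with $\beta=\alpha+j\delta$, starting from a weight with finite part $\lambda'$. Its integer is $n=(\lambda'+\rho|\alpha)+j\kappa$. The step changes $\varepsilon$ by
$$nj+n^2-n(\lambda'|\alpha)=n\big(j+j\kappa+(\rho|\alpha)\big).\tag{6}$$
This is positive. If $j=0$ then $\alpha>0$, and if $j\geq1$ we use $\kappa>h$ and $(\rho|\alpha)\ge1-h$.

(a) The $\mathfrak h$-weight $-\lambda$ first occurs in $V_Q$ in degree $|\lambda|^2/2$. There its weight space is spanned by $e^{-\lambda}$, which is a lowest weight vector for $\mathfrak g$. By Lemma 1(c), $C$ of the Weyl module begins with a line in weight $\varepsilon(\Lambda)$. By (6), all composition factors other than the head have larger $\varepsilon$, so they contribute nothing in that weight. Exactness gives (a).

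(b) A composition factor of $N_k$ has its top in positive degree. So a chain leading to it from $k\Lambda_0$ has a first step with $j\ge1$. At the start of that step $\lambda'+\rho\in W\rho$. Hence $j\kappa\in\mathbb Z$, so $k$ is rational and $j\ge b$. Also $n\ge b\kappa-h+1=n_k$. Therefore (6) is at least $n_k(n_k+b)$. Now apply (a) and exactness. ∎

For integral $k$ the bound is $(k+1)(k+2)$. For non-integral rational $k$ we have $n_k\ge2k+3$ and $n_k\ge h+2$.

### 6.2. A vector of negative norm

**Proposition 5.** *Let $m\ge1$ be an integer and $m-1<k<m$. Then $C_k$ contains a $\Gamma$-fixed vector $v$ of weight $D=(m+1)(m+2)$ with $H_k(v,v)<0$.*

*Proof.* Let $U_s$ be the $\Gamma$-fixed part of the weight $D$ subspace of $C_s$. By Proposition 3 these spaces form a vector bundle.

By Lemma 4(b), $H_s$ is nondegenerate on $U_s$ for all real $s>m-1$ with $s\ne m$. So its signature is constant on $(m-1,m)$ and on $(m,\infty)$. On the second interval it is positive definite, because the form on $L_{m+1}\otimes V_Q$ is positive definite. It therefore suffices to find a local section of $U_s$ whose norm has a simple zero at $s=m$. We use the first layer of the Jantzen filtration.

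The module $N_m$ is generated by the singular vector $x=e_\theta(-1)^{m+1}\mathbf 1$. Its highest weight $\Lambda$ has finite part $\lambda=(m+1)\theta$, and $\varepsilon(\Lambda)=D$. By Lemma 4(a), $C(N_m)$ is spanned in weight $D$ by a vector $v_0$. Its image $\bar v_0$ spans $C(L(\Lambda))$ in weight $D$.

*The vector $v_0$ is fixed by $\Gamma$.* Its line is $\Gamma$-stable. Take the component of $\bar v_0$ of least degree in the first tensor factor. By invariance it is killed by all $y'(n)$ with $n>0$, so it lies in $E_\lambda\otimes V_Q$, where $E_\lambda$ is the top of $L(\Lambda)$. Being a nonzero $\mathfrak g$-invariant, it contains $x\otimes e^{-\lambda}$ with nonzero coefficient.

Now $e^{-\lambda}$ is proportional to $f_\theta(-2m-1)\cdots f_\theta(-3)f_\theta(-1)\mathbf 1$, which has $m+1$ factors. Each element of $\Gamma$ scales $e_\theta$ and $f_\theta$ by inverse scalars. So it fixes $x\otimes e^{-\lambda}$, and hence it fixes $v_0$.

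*The zero is simple.* Let $\dot H$ be the derivative at $s=m$ of the contravariant form of $V^s$, restricted to $N_m$. Differentiating the contravariance identity shows that $\dot H$ is contravariant; the extra terms vanish because $N_m$ is the radical. At level $s$ the norm of $x$ is
$$(m+1)!\,s(s-1)\cdots(s-m),$$
so $\dot H(x,x)\ne0$. Hence $\dot H$ descends to a nondegenerate form on $L(\Lambda)$. By Lemma 1(b), $\bar v_0$ has nonzero norm for the product of this form with the form of $V_Q$.

Choose a local analytic section $v(s)\in U_s$ with $v(m)=v_0$. Since $v_0$ lies in the radical of $H_m$ on $A_m$, the function $H_s(v(s),v(s))$ vanishes at $m$. For the same reason, its derivative there is the nonzero norm just found. ∎

### 6.3. Automorphisms

Let $R$ be Zhu's $C_2$-algebra of $C_k$, that is, the quotient of $C_k$ by the span of all $a_{(-2)}b$.

**Lemma 6.** *Let $\kappa\ne0,-1$. Every automorphism of $C_k$ acts on $R$ as some element of $\Gamma$ does.*

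*Proof.* The $C_2$-algebra of $\pi^\nu$ is $\mathbb C[\mathfrak h]$, so $\mu$ induces a homomorphism $R\to\mathbb C[\mathfrak h]$. Write $[w]$ for the image of $w\in C_k$.

Let $w$ have weight $d$. By Steps 1 and 2 of §4, $[w]$ is $(\kappa+1)^d$ times the restriction to $\mathfrak h$ of the class of $w$ in $\operatorname{gr}_d$. The $w_i$ generate $R$, so Chevalley's theorem gives a $\Gamma$-equivariant isomorphism $R\cong\mathbb C[\mathfrak h]^W$.

By Wick's formula,
$$[a_{(1)}b]=\nu\,(\nabla[a]\,|\,\nabla[b]).$$
Indeed, take monomials in $\pi^\nu$ containing $s$ and $s'$ derivatives. The terms of their $(1)$-product with $j\geq1$ contractions contain $s+s'+2j-2$ derivatives. Only $j=1$, $s=s'=0$ survives in the $C_2$-algebra.

Thus an automorphism of $C_k$ induces a graded automorphism $\sigma$ of $\mathbb C[\mathfrak h]^W$ preserving the pairing $(\nabla P|\nabla P')$. Near a general point of $\mathfrak h$, it lifts to a local biholomorphism $g$ of $\mathfrak h$ with $\sigma P=P\circ g$.

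The map $g$ preserves the flat metric, so it is affine. It preserves the Euler field, so it is linear. It is therefore an orthogonal map preserving $\mathbb C[\mathfrak h]^W$, and so it normalizes $W$. It permutes the reflections, and since all roots have the same length, it permutes the roots. Hence $g\in W\rtimes\Gamma$. ∎

### 6.4. End of the proof

Let $k>0$ be non-integral. By Lemma 4(b), the map $C_k\to\bar C_k$ is bijective in weights $\le2h$.

Since $C_k$ is freely generated, it is presented by the generators $w_i$ and their operator product relations [DSK]. These relations have weight less than $2h$. Hence every linear or antilinear automorphism of $\bar C_k$ lifts uniquely to $C_k$. Conversely, automorphisms of $C_k$ descend to $\bar C_k$, and we identify the two.

Let $\mathcal U$ be the group of automorphisms acting trivially on $R$. Its elements act trivially on the associated graded of Li's filtration, which is generated by $R$ as a differential algebra [Li]. So they are unipotent in each weight.

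Suppose that $H'(a,b)=(\Theta'a,b)$ is positive definite on $\bar C_k$. For $u\in\mathcal U$, the $H'$-adjoint $u^*=\Theta'u^{-1}\Theta'$ also lies in $\mathcal U$. Then $u^*u$ is positive and unipotent, so $u^*u=1$. Thus $u$ is unitary and unipotent, so $u=1$.

By Lemma 6, the automorphism $\Theta\Theta'$ therefore equals some $\gamma\in\Gamma$. For the vector $v$ of Proposition 5,
$$H'(v,v)=(\Theta\gamma v,v)=H_k(v,v)<0 .$$
This contradiction proves Theorem B. ∎

## 7. Explicit generators: proof of Theorem C

Let $\mathfrak g=\mathfrak{sl}_N$, so that $\kappa=k+N$. Let $\mathcal V$ be the universal affine vertex algebra of $\mathfrak{gl}_N$ for the form $k\operatorname{tr}(xy)+\operatorname{tr}x\operatorname{tr}y$, with currents $E'_{ij}$.

Let $\mathcal F$ be the algebra of $N$ charged fermions, with $\{\varphi_i(a),\varphi_j^*(b)\}=\delta_{ij}\delta_{a+b,0}$ for $a,b\in\mathbb Z+\frac12$. Its currents are $E''_{ij}={:}\varphi_i\varphi_j^*{:}$. Put $E_{ij}=E'_{ij}+E''_{ij}$.

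Adjoin a commuting variable $u$, and Grassmann variables $\tau_1,\dots,\tau_N$ that anticommute with the fermions. Define the operators
$$M_{ij}=\delta_{ij}(u+T)+E'_{ij}(-1),\qquad \eta_j=\sum_i\tau_iM_{ij},\qquad \xi=\sum_i\tau_i\,\varphi_i(-\tfrac12),$$
where $T$ is the translation operator of $\mathcal V\otimes\mathcal F$.

For $J\subset\{1,\dots,N\}$, let $\eta_J$ and $\varphi^*_J$ be the products of the $\eta_j$ and of the $\varphi_j^*(-\frac12)$ over $j\in J$, in increasing order. Let $\operatorname{sgn}(J)$ be the sign of the permutation listing $J^c$ and then $J$, each increasingly. Put $Z_J=\operatorname{sgn}(J)\,\eta_{J^c}\varphi_J^*\mathbf 1$. Define vectors $D_j$ of weight $j$ by
$$\boxed{\ \tau_1\cdots\tau_N\sum_{j=0}^ND_j\,u^{N-j}=\sum_{J}(-1)^{|J|}\binom{\kappa}{|J|}\,\xi^{|J|}Z_J .\ }\tag{7}$$
At $\kappa=0$ only $J=\varnothing$ survives, and (7) is the column determinant of Chervov and Molev [CM]. The computation below extends theirs.

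The $D_j$ have fermion charge zero. So they lie in $A_k\otimes\mathcal H$, where $\mathcal H$ is generated by the two trace currents. Let $w_j\in A_k$ be the image of $D_j$ under the graded projection $\mathcal H\to\mathbb C\mathbf 1$. This projection commutes with $\mathfrak{sl}_N[t]$.

Only $J=\varnothing$ contributes to $w_j$ in PBW degree $j$. Hence the symbols of $w_2,\dots,w_N$ are the coefficients of the characteristic polynomial on $\mathfrak{sl}_N$. By Proposition 3, it suffices to show that the $D_j$ are killed by $\mathfrak{gl}_N$ and by $E_{11}(1)$, since these generate a Lie algebra containing $\mathfrak{sl}_N[t]$.

**Invariance under $\mathfrak{gl}_N$.** The commutator $[M_{ij},M_{pq}]$ is symmetric in $i$ and $p$, so the $\eta_j$ anticommute. Also
$$[E'_{ab}(0),\eta_l]=\tau_bM_{al}-\delta_{al}\eta_b .\tag{8}$$
Let $E_{ab}$ act on the Grassmann variables by $\tau_i\mapsto-\delta_{ai}\tau_b$. For the combined action, $\xi$ is invariant, and $\eta_l$ and $\varphi^*_l$ transform in the same way as $\tau_l$. For fixed $m$, the sum $\sum_{|J|=m}Z_J$ is a complete antisymmetrization. It therefore transforms in the same way as $\tau_1\cdots\tau_N$. So the $D_j$ are invariant.

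**Invariance under $E_{11}(1)$.** We have
$$\zeta_j:=[E_{11}(1),\eta_j]=\tau_j\big(E_{11}(0)+1\big)+\tau_1E'_{1j}(0)+\delta_{1j}\Big(k\tau_1-\sum_i\tau_iE'_{i1}(0)\Big).$$
By (8),
$$\{\zeta_j,\eta_l\}=\delta_{1j}(\tau_1\eta_l+\tau_l\eta_1)\qquad(l\ne1).\tag{9}$$

Fix $J\subset\{2,\dots,N\}$. Put $m=|J|$, $J'=\{2,\dots,N\}\setminus J$ and $v=\varphi_J^*\mathbf 1$. Both $v$ and $\varphi_1^*(-\frac12)v$ are killed by $E_{11}(1)$. For $l\ne1$,
$$\zeta_l\,\varphi_1^*(-\tfrac12)v=0,\qquad \zeta_lv=\tau_lv,\qquad \zeta_1v=(k+1)\tau_1v .$$
Using (9) and $\partial_u\eta_l=\tau_l$, we get $E_{11}(1)Z_{J\cup\{1\}}=0$ and
$$E_{11}(1)\eta_{J'}v=(\partial_u\eta_{J'})v,\qquad \zeta_1\eta_{J'}v=(k+1+|J'|)\,\tau_1\eta_{J'}v-\eta_1(\partial_u\eta_{J'})v .$$
Put $Z'=\operatorname{sgn}(J)\eta_{J'}v$, so that $Z_J=\eta_1Z'$. Since $k+1+|J'|=\kappa-m$, these identities give
$$E_{11}(1)Z_J=(\kappa-m)\tau_1Z'.$$

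Next, $[E_{11}(1),\xi]=\tau_1\varphi_1(\frac12)$ commutes with $\xi$. Moreover
$$\varphi_1(\tfrac12)Z_J=0,\qquad \varphi_1(\tfrac12)Z_{J\cup\{1\}}=Z'.$$
With $c_m=(-1)^m\binom\kappa m$, we conclude that
$$E_{11}(1)\big(c_m\xi^mZ_J+c_{m+1}\xi^{m+1}Z_{J\cup\{1\}}\big)=\big((\kappa-m)c_m+(m+1)c_{m+1}\big)\xi^m\tau_1Z'=0 .$$
Summing over $J$ proves the invariance. The statement about $\bar C_k$ follows from the surjectivity of $C_k\to\bar C_k$. ∎
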